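# Null controllability and the cost of fast controls for the heat equation on the Brownian and stable random trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the heat equation on the $\alpha$-stable continuum random tree, $1<\alpha\le 2$, with one scalar control acting at the root. The case $\alpha=2$ is the Brownian tree. We prove that, almost surely, the spectrum is simple, no eigenfunction vanishes at the root, and the equation is null controllable at every time $T>0$. As $T\to0$, the control cost is $\exp(T^{-d+o(1)})$, where $d=\alpha/(\alpha-1)$ is the Hausdorff dimension of the tree. The same holds at almost every point, and every set of positive measure is a control set.

## 1. Introduction and main results

A basic question in the control of parabolic equations is whether a single scalar input can drive the whole state to zero. When it can, one would like to know how fast the cost grows as the available time $T$ tends to zero.

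On an interval, both questions are well understood. Fattorini and Russell [12] proved boundary null controllability by the moment method, which rests on the following notion.

**Definition 1.1.** A family $\{q_k\}\subset L^2(0,T)$ is *biorthogonal* to $\{e^{-\lambda_kt}\}$ if $\int_0^Tq_k(t)e^{-\lambda_jt}\,dt=\delta_{jk}$ for all $j,k$.

The cost on an interval is of order $e^{C/T}$, the lower bound being due to Güichal [14]. If the eigenfunctions are too small at the control point, or if the eigenvalues condense, a positive minimal time may appear [8, 2]. Bounds for biorthogonal families without a gap condition, explicit in $T$, are given in [13] for sequences with counting function of order $\sqrt r$ and clusters of bounded size.

Both obstructions occur on networks. Dáger and Zuazua [7] studied finite trees controlled at the root. There, the spectra of the subtrees issuing from a common vertex must be disjoint, and null controllability depends on arithmetic properties of the lengths. For fractal trees the difficulty is greater, since there are infinitely many vertices at all scales. Symmetric self-similar fractals often carry localized eigenfunctions [4], and are then not even approximately controllable from small open sets.

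The most studied fractal trees are random. The Brownian tree [1] and the stable trees [9] are the scaling limits of large critical Galton–Watson trees. Croydon and Hambly [5, 6] found the asymptotics of their eigenvalue counting functions. To our knowledge, the following questions have remained open for these trees.

1. Is the spectrum simple, and can an eigenfunction vanish on a set of positive measure?
2. Is the heat equation null controllable, and at what cost?

The purpose of this work is to answer them.

Let $(\mathcal T,d)$ be a compact real tree with root $\rho$, and let $\mu$ be a Borel probability measure with full support. We write $[x,y]$ for the arc from $x$ to $y$, and define $x\wedge y$ by $[\rho,x]\cap[\rho,y]=[\rho,x\wedge y]$. The natural Dirichlet form is $\mathcal E(u,w)=\int u'w'$, the integral being taken with respect to length [16, 3]. The functions in its domain are continuous and satisfy

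$$
|u(x)-u(y)|^2\le d(x,y)\,\mathcal E(u,u),\qquad u(x)-u(\rho)=\mathcal E\big(u,g(x,\cdot)\big), \tag{1.1}
$$

where $g(x,y):=d(\rho,x\wedge y)$. The associated operator $L\ge0$ on $L^2(\mu)$ has compact resolvent. We denote by $0=\lambda_0<\lambda_1\le\cdots$ its eigenvalues and by $\{\phi_k\}$ a real orthonormal basis of eigenfunctions, with $\phi_0=1$.

Given $x\in\mathcal T$, we consider the problem

$$
\partial_ty+Ly=v(t)\,\delta_x\quad\text{in }(0,T),\qquad y(0)=y_0\in L^2(\mu), \tag{1.2}
$$

with $v\in L^2(0,T)$. By (1.1), $\delta_x$ is continuous on the form domain, so (1.2) has a unique solution $y\in C([0,T];L^2(\mu))$. The *control cost* is

$$
\mathcal K_x(T):=\sup_{\|y_0\|=1}\ \inf\big\{\|v\|_{L^2(0,T)}:\ y(T)=0\big\}\in[0,\infty].
$$

By duality, it is also the best constant in

$$
\|e^{-TL}f\|^2\le\mathcal K_x(T)^2\int_0^T|(e^{-tL}f)(x)|^2\,dt,\qquad\forall f\in L^2(\mu). \tag{1.3}
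$$

From now on, $\mathcal T$ is the $\alpha$-stable tree of mass one, with $\alpha\in(1,2]$, and

$$
\beta:=1-\frac1\alpha .
$$

Thus $\mathcal T$ is coded by the normalized excursion $e:[0,1]\to[0,\infty)$ of the height process with branching mechanism $\psi(u)=u^\alpha$. This means that there is a continuous surjection $p:[0,1]\to\mathcal T$ such that $p(0)=p(1)=\rho$,

$$
d(p(s),p(t))=e(s)+e(t)-2\min_{[s,t]}e,\qquad s\le t,
$$

and $\mu$ is the image of Lebesgue measure by $p$. Almost surely, the Hausdorff dimension of $\mathcal T$ is $1/\beta$ [10], and by [5, 6]

$$
\#\{k:\lambda_k\le\lambda\}\sim c_\alpha\,\lambda^{1/(1+\beta)}\qquad(\lambda\to\infty), \tag{1.4}
$$

with $c_\alpha>0$. The growth in (1.4) is faster than $\sqrt\lambda$, and (1.4) gives no lower bound on the gaps. In particular, the estimates in [12, 13] do not apply.

Our first main result concerns the spectrum.

**Theorem 1.1.** *Almost surely, all the eigenvalues of $L$ are simple. Moreover, for every $\gamma\in\big(\frac1{1+\beta},1\big)$ there is a finite random constant $C$ such that:*

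1. *For every $k\ge0$,*
$$
|\phi_k(\rho)|\ge e^{-C(1+\lambda_k^\gamma)}\qquad\text{and}\qquad\lambda_{k+1}-\lambda_k\ge e^{-C(1+\lambda_k^\gamma)}. \tag{1.5}
$$
2. *For every $T\in(0,1]$ there is a family $\{q_k\}_{k\ge0}$, biorthogonal to $\{e^{-\lambda_kt}\}_{k\ge0}$ in $L^2(0,T)$, with*
$$
\|q_k\|_{L^2(0,T)}\le\exp\Big[C\big(\lambda_k^\gamma+T^{-\gamma/(1-\gamma)}\big)\Big],\qquad\forall k\ge0. \tag{1.6}
$$

The second main result gives the exponent of the cost of fast controls.

**Theorem 1.2.** *Almost surely, system (1.2) with $x=\rho$ is null controllable at every time $T>0$. For every $\varepsilon>0$ there are positive and finite random constants $c$, $C$, $T_0$ such that*

$$
\exp\big(c\,T^{-1/\beta}\big)\le\mathcal K_\rho(T)\le\exp\big(C\,T^{-1/\beta-\varepsilon}\big),\qquad\forall T\in(0,T_0). \tag{1.7}
$$

*In particular,*
$$
\lim_{T\to0}\frac{\log\log\mathcal K_\rho(T)}{\log(1/T)}=\frac{\alpha}{\alpha-1}=\dim_H\mathcal T .
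$$

**Remark 1.1.** On the Brownian tree the cost is therefore $\exp(T^{-2+o(1)})$, to be compared with $e^{C/T}$ on an interval. We do not know whether $\varepsilon$ can be removed from (1.7), and we do not claim that the bounds (1.5) are optimal. $\square$

The main step is a lower bound for a pair of Fredholm determinants on the whole half-line $[0,\infty)$. We compute this pair along the tree and show that it can be too small only if two subtrees issuing from the same point have nearly equal eigenvalues. This is a quantitative version, at all scales, of the condition of [7]. We then exclude such coincidences by averaging over the ratio of the masses of the two subtrees, in the spirit of Wegner's estimate [18].

The paper is organized as follows. Section 2 introduces the determinants and collects the properties of stable trees that we need. Theorem 1.1 is proved in Section 3 and Theorem 1.2 in Section 4. Section 5 deals with other control points and with distributed controls. The Appendix contains a computation on stable trees.

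## 2. Some general properties of measured trees. Some examples

In this section, a *measured tree* $\tau$ is a compact rooted real tree with a finite Borel measure $\mu$, not necessarily of full support. Let $G_\tau$ be the integral operator with kernel $g$ on $L^2(\tau,\mu)$. The kernel is continuous and positive semidefinite, so $G_\tau\ge0$ is of trace class, with

$$
\operatorname{tr}G_\tau=\int_\tau d(\rho,x)\,d\mu(x). \tag{2.1}
$$

We set

$$
D_\tau(z):=\det(I-zG_\tau),\qquad m_\tau(z):=z\,\langle(I-zG_\tau)^{-1}\mathbf 1,\mathbf 1\rangle,\qquad N_\tau:=D_\tau\,m_\tau ,
$$

and $X_\tau:=(D_\tau,N_\tau)$. The formula for rank-one perturbations of a Fredholm determinant [17] gives

$$
\det\big(I-z(G_\tau+\ell\,\mathbf 1\otimes\mathbf 1)\big)=D_\tau(z)-\ell N_\tau(z),\qquad\forall\ell\in\mathbb R. \tag{2.2}
$$

Hence $N_\tau$ is entire. If $\tau$ is a point without mass, then $X_\tau=(1,0)$.

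The pair $X_\tau$ obeys the usual recursion for characteristic polynomials of trees.

**Lemma 2.1.**

1. *If $\tau'$ is obtained by attaching a massless segment of length $\ell$ below the root of $\tau$, the free end being the new root, then $X_{\tau'}=(D_\tau-\ell N_\tau,\ N_\tau)$.*
2. *If $\tau''$ is obtained by gluing $\tau$ and $\tau'$ at their roots, then $X_{\tau''}=(D_\tau D_{\tau'},\ N_\tau D_{\tau'}+D_\tau N_{\tau'})$.*
3. *If $\tau_j$ denotes $\tau$ with the measure restricted to a Borel set $E_j$, and $\mu(\tau\setminus E_j)\to0$, then $X_{\tau_j}(z)\to X_\tau(z)$ for every $z$.*

*Proof.* In item 1, $G_{\tau'}=G_\tau+\ell\,\mathbf 1\otimes\mathbf 1$. Applying (2.2) to both trees gives $D_{\tau'}-sN_{\tau'}=D_\tau-(\ell+s)N_\tau$ for all $s$.

In item 2, $G_{\tau''}=G_\tau\oplus G_{\tau'}$. So the determinants multiply and the functions $m$ add.

In item 3, multiplication by $1_{E_j}$ tends strongly to the identity. The compressions of $G_\tau+\ell\,\mathbf 1\otimes\mathbf 1$ therefore converge in trace norm, and we conclude by (2.2) with $\ell=0$ and $\ell=1$. $\square$

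For the tree $\mathcal T$ itself we drop the subscript. The link with $L$ is the following.

**Lemma 2.2.** *Let $\lambda$ be an eigenvalue of $L$. Then $N(\lambda)=0$. If in addition $D(\lambda)\ne0$, then $\lambda$ is simple and its normalized eigenfunction $\phi$ satisfies*

$$
\phi(\rho)^2\,N'(\lambda)=D(\lambda). \tag{2.3}
$$

*Proof.* Testing the eigenvalue equation with $g(x,\cdot)$ and with $\mathbf 1$, and using (1.1), we obtain

$$
(I-\lambda G)\phi=\phi(\rho)\mathbf 1,\qquad\lambda\langle\phi,\mathbf 1\rangle=0 . \tag{2.4}
$$

Assume first that $D(\lambda)\neq0$. Then $\phi=\phi(\rho)u$ with $u=(I-\lambda G)^{-1}\mathbf 1$. So $\lambda$ is simple, $\phi(\rho)\ne0$, and $m(\lambda)=\lambda\langle u,\mathbf 1\rangle=0$. Furthermore,
$$
m'(\lambda)=\langle(I-\lambda G)^{-2}\mathbf 1,\mathbf 1\rangle=\|u\|^2=\phi(\rho)^{-2},
$$
which gives (2.3).

Assume now that $D(\lambda)=0$, so that $\lambda>0$. Take $w\ne0$ in the kernel of $I-\lambda G$. Pairing (2.4) with $w$ gives $\phi(\rho)\langle w,\mathbf 1\rangle=0$. Hence one of $\phi$, $w$ lies in this kernel and is orthogonal to $\mathbf 1$. The left-hand side of (2.2) then vanishes at $z=\lambda$ for every $\ell$, and $N(\lambda)=0$. $\square$

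A *branch at* $b\in\mathcal T$ is the closure of a connected component of $\mathcal T\setminus\{b\}$ that does not contain $\rho$. We view it as a measured tree with root $b$.

**Definition 2.1.** Let $\Lambda\ge2$. We say that $\mathcal T$ is *$\Lambda$-resonant* if there are two distinct branches $\tau,\tau'$ at the same point, and eigenvalues $\kappa$ of $G_\tau$ and $\kappa'$ of $G_{\tau'}$, such that

$$
\kappa,\kappa'\ge\frac1{2\Lambda}\qquad\text{and}\qquad|\log(\kappa/\kappa')|\le\Lambda^{-7}. \tag{2.5}
$$

**Remark 2.1.** Some condition of this kind is necessary. Suppose that two branches at $b$ are isomorphic. Take an eigenfunction of one of them with Dirichlet condition at $b$, put its opposite on the other branch, and extend by zero. This is an eigenfunction of $L$ vanishing at $\rho$, so the root controls nothing in that direction. For a star made of two uniform segments attached to a stem, (2.5) says that the ratio of their lengths is very close to a quotient of two odd integers of controlled size. $\square$

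We will use the following properties of the stable tree.

**Proposition 2.3.**

1. *Almost surely, $\mu$ has no atoms and is carried by the leaves, and $e$ is Hölder continuous of every order $\theta<\beta$.*
2. *If $x$ has law $\mu$ given $\mathcal T$, then $\mathcal T$ re-rooted at $x$ has the same law as $\mathcal T$.*
3. *One has $\mathbb E\operatorname{tr}G<\infty$.*
4. *Given $\mathcal T$, let $x_1,x_2$ be independent with law $\mu$, and let $\tau_i$ be the branch at $x_1\wedge x_2$ containing $x_i$. Let $\widetilde\tau_i$ be obtained from $\tau_i$ by dividing the measure by $\mu(\tau_i)$ and the distances by $\mu(\tau_i)^\beta$. Then $\widetilde\tau_1$, $\widetilde\tau_2$ and $\xi:=\log\big(\mu(\tau_1)/\mu(\tau_2)\big)$ are independent. Each $\widetilde\tau_i$ has the law of $\mathcal T$, and $\xi$ has a bounded density.*

Item 1 is in [9, 10] and item 2 in [11]. Items 3 and 4 are known consequences of the spinal decomposition of [10]. We derive them in the Appendix.

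## 3. Proof of the first main result

In the rest of the paper, $C$ denotes a finite constant which may change from line to line. It may depend on the tree and on the exponents $\gamma$, $\theta$, $\varepsilon$, but not on $k$, $z$, $\Lambda$ or $T$.

Theorem 1.1 will follow from the next estimate.

**Theorem 3.1.** *Almost surely, for every $\gamma\in\big(\frac1{1+\beta},1\big)$ there is $C$ such that*

$$
|D(z)|+|N(z)|\le e^{C(1+|z|^\gamma)},\qquad\forall z\in\mathbb C, \tag{3.1}
$$

$$
|D(\lambda)|+|N(\lambda)|\ge e^{-C(1+\lambda^\gamma)},\qquad\forall\lambda\ge0. \tag{3.2}
$$

We postpone its proof to Subsections 3.1 and 3.2.

*Proof of Theorem 1.1.* By Lemma 2.2 and (3.2), we have $N(\lambda_k)=0$ and $|D(\lambda_k)|\ge e^{-C(1+\lambda_k^\gamma)}$. Thus every eigenvalue is simple and (2.3) holds.

By (3.1) and Cauchy's estimates, $|N'|$ and $|N''|$ are at most $e^{C(1+\lambda_k^\gamma)}$ on $[\lambda_k,\lambda_k+1]$. Together with (2.3), this gives the first inequality in (1.5).

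Since $|\phi_k|\le1$ at some point, (1.1) yields $|\phi_k(\rho)|\le1+C\sqrt{\lambda_k}$. Using (2.3) again,

$$
|N'(\lambda_k)|\ge e^{-C(1+\lambda_k^\gamma)} . \tag{3.3}
$$

If $\lambda_{k+1}-\lambda_k\le1$, Taylor's formula and $N(\lambda_{k+1})=N(\lambda_k)=0$ show that $|N'(\lambda_k)|\le(\lambda_{k+1}-\lambda_k)\sup_{[\lambda_k,\lambda_k+1]}|N''|$. This gives the second inequality in (1.5).

For item 2 we use the classical construction by an entire function and a multiplier (see [12, 13]), with a multiplier of Ingham type [15]. By (3.1), $N(0)=0$ and $\lambda_1>0$, there is $a\ge1$ such that

$$
\left|\frac{N(is)}{is-\lambda_k}\right|\le Ce^{(a-1)|s|^\gamma},\qquad\forall s\in\mathbb R,\quad\forall k\ge0 .
$$

For an integer $J\ge1$, put

$$
b_j:=2e\left(\frac a{\max\{j,J\}}\right)^{1/\gamma},\qquad B(z):=\prod_{j\ge1}\frac{1-e^{-b_jz}}{b_jz}.
$$

We have $\sum_jb_j\le CJ^{1-1/\gamma}$. So we can choose $J\le CT^{-\gamma/(1-\gamma)}$ such that $\sum_jb_j\le T$. Then $B$ is the Laplace transform of a probability measure on $[0,T]$, namely the convolution of the uniform laws on the intervals $[0,b_j]$.

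At $z=is$, the $j$-th factor has modulus at most $\min\{1,2/(b_j|s|)\}$. If $a|s|^\gamma\ge J$, all the factors with $j\le a|s|^\gamma$ have modulus at most $1/e$. Therefore

$$
|B(is)|\le e^{J+1-a|s|^\gamma},\qquad\forall s\in\mathbb R .
$$

On the other hand, $(1-e^{-t})/t\ge1/(1+t)$ for $t>0$. Hence, for $\lambda\ge0$,

$$
-\log B(\lambda)\le\int_0^\infty\log\big(1+2e\,a^{1/\gamma}\lambda\,t^{-1/\gamma}\big)\,dt=C\lambda^\gamma .
$$

Now define the entire function

$$
F_k(z):=\frac{N(z)\,B(z)}{(z-\lambda_k)\,N'(\lambda_k)\,B(\lambda_k)} .
$$

It is real on $\mathbb R$ and satisfies $F_k(\lambda_j)=\delta_{jk}$. As $\gamma<1$, the function $e^{zT/2}F_k(z)$ has exponential type at most $T/2$. The previous bounds and (3.3) give

$$
|F_k(is)|\le\exp\big[C(J+\lambda_k^\gamma)-|s|^\gamma\big],\qquad\forall s\in\mathbb R .
$$

By the Paley–Wiener theorem, $F_k(z)=\int_0^Tq_k(t)e^{-zt}dt$ for a real function $q_k\in L^2(0,T)$. The family $\{q_k\}$ is biorthogonal to the exponentials, and Plancherel's identity gives (1.6). $\square$

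### 3.1. A deterministic estimate

**Proposition 3.2.** *Assume that $\mu$ has no atoms and is carried by the leaves, and that for some $H\ge1$ and $\theta\in(0,1)$,*

$$
d(p(s),p(t))\le H|s-t|^\theta,\qquad\forall s,t\in[0,1].
$$

*Then there is $C=C(H,\theta)$ such that, for every $\Lambda\ge2$,*

$$
|D(z)|+|N(z)|\le\exp\big(C\Lambda^{1/(1+\theta)}\big),\qquad|z|\le\Lambda .
$$

*If $\mathcal T$ is not $\Lambda$-resonant, then also*

$$
|D(z)|+|N(z)|\ge\exp\big(-C\Lambda^{1/(1+\theta)}\log\Lambda\big),\qquad z\in[0,\Lambda].
$$

*Proof.* Fix $|z|\le\Lambda$ and set

$$
n:=\big\lceil(2H\Lambda)^{1/(1+\theta)}\big\rceil,\qquad r:=Hn^{-\theta}.
$$

Then $\Lambda r\le n/2$ and $1/n\le r\le H$. For a measured tree $\tau$, we write

$$
\|\tau\|:=\max\{|D_\tau(z)|,\ r|N_\tau(z)|\}.
$$

It suffices to prove that $\|\mathcal T\|\le e^{Cn}$ and, in the second case, that $\|\mathcal T\|\ge\Lambda^{-Cn}$.

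**Step 1. A finite skeleton.** Let $\mathcal S$ be the union of the arcs $[\rho,p(j/n)]$, $0\le j\le n$. It is a finite tree with at most $n$ leaves other than the root, and $\mu(\mathcal S)=0$. It is covered by the arcs joining consecutive points $p(j/n)$. So its total length is at most $nr$.

The closure of each component $O$ of $\mathcal T\setminus\mathcal S$ is a branch at a point $b\in\mathcal S$. We call these branches *small*.

The set $p^{-1}(O)$ is an interval. Indeed, if $s<t$ belong to it, then $e>d(\rho,b)$ on $[s,t]$, and so $p([s,t])\subset O$. This interval contains no point $j/n$, and its endpoints are mapped to $b$. Hence a small branch $\tau$ has mass at most $1/n$ and height at most $r$. By (2.1),

$$
\Lambda\operatorname{tr}G_\tau\le\frac n2\,\mu(\tau)\le\frac12 .
$$

Since $1-t\ge e^{-2t}$ on $[0,1/2]$, we deduce

$$
e^{-n\mu(\tau)}\le|D_\tau(z)|\le e^{n\mu(\tau)},\qquad r|m_\tau(z)|\le2\Lambda r\,\mu(\tau)\le n\mu(\tau). \tag{3.4}
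$$

**Step 2. The elementary operations.** By item 1 of Lemma 2.1, attaching a segment of length $\ell$ multiplies $\|\cdot\|$ by a factor between $(1+\ell/r)^{-1}$ and $1+\ell/r$.

By item 2, gluing a tree $\tau$ with $D_\tau(z)\ne0$ at the root of a tree $\tau'$ replaces $X_{\tau'}$ by

$$
D_\tau\cdot\big(D_{\tau'},\ N_{\tau'}+m_\tau D_{\tau'}\big).
$$

This multiplies $\|\tau'\|$ by a factor between

$$
\frac{|D_\tau(z)|}{1+r|m_\tau(z)|}\qquad\text{and}\qquad|D_\tau(z)|\,\big(1+r|m_\tau(z)|\big). \tag{3.5}
$$

By (3.4), the factor lies between $e^{-2n\mu(\tau)}$ and $e^{2n\mu(\tau)}$ when $\tau$ is a small branch.

Consequently, suppose that we attach a segment of length $\ell\ge0$ and, along it, small branches of total mass $M$. Then $\|\cdot\|$ is multiplied by a factor between

$$
e^{-\ell/r-2nM}\qquad\text{and}\qquad e^{\ell/r+2nM}. \tag{3.6}
$$

This is clear for finitely many branches, and the general case follows from item 3 of Lemma 2.1.

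**Step 3. The vertices of the skeleton.** The vertices of $\mathcal S$ are its root, its leaves and its branch points. At a vertex $x$, call *large* the branches that meet $\mathcal S\setminus\{x\}$, and let $j_x$ be their number. Let $\mathcal T_x$ be the tree of descendants of $x$.

Each large branch at $x$ corresponds to an edge $[x,y]$ of $\mathcal S$. It is obtained from $\mathcal T_y$ by an operation of type (3.6). In turn, $\mathcal T_x$ is obtained by gluing the large branches at $x$, and then the small ones. If $j_x=0$, we start from a point, for which $\|\cdot\|=1$.

In this construction of $\mathcal T$, every edge and every small branch is used once. So the exponents $\ell/r+2nM$ add up to at most $3n$. The number of gluings between large branches is $\sum_x(j_x-1)_+\le n$.

By item 2 of Lemma 2.1, gluing two trees $\tau,\tau'$ gives a tree of norm at most $2\|\tau\|\|\tau'\|$. By induction from the leaves to the root,

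$$
\|\mathcal T\|\le2^ne^{3n}.
$$

**Step 4. The lower bound.** Let now $z\in[0,\Lambda]$, and assume that $\mathcal T$ is not $\Lambda$-resonant. Call a branch $\tau$ *exceptional* if

$$
|1-z\kappa|\le\tfrac14\Lambda^{-7}
$$

for some eigenvalue $\kappa$ of $G_\tau$. Such an eigenvalue satisfies $\kappa\ge1/(2\Lambda)$. Two exceptional branches at the same point would thus satisfy (2.5). So there is at most one at each vertex.

If $\tau$ is not exceptional, then $D_\tau(z)\ne0$ and $\|(I-zG_\tau)^{-1}\|\le4\Lambda^7$. Therefore

$$
r|m_\tau(z)|\le R:=4H\Lambda^8\qquad\text{and}\qquad|D_\tau(z)|\ge\|\tau\|/R .
$$

By (3.5), gluing $\tau$ to an arbitrary tree multiplies the norm of the latter by at least $\|\tau\|/(2R^2)$.

At each vertex, we start with the exceptional large branch if there is one, and we glue the other large branches to it one at a time. The induction of Step 3 now gives

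$$
\|\mathcal T\|\ge(2R^2)^{-n}e^{-3n}.
$$

This ends the proof. $\square$

### 3.2. Absence of resonances and proof of Theorem 3.1

**Proposition 3.3.** *Almost surely, $\mathcal T$ is $2^j$-resonant for only finitely many integers $j$.*

*Proof.* Let $A_\Lambda$ be the event that $\mathcal T$ is $\Lambda$-resonant and has height at most $\Lambda/2$. With the notation of item 4 of Proposition 2.3, let $A'_\Lambda$ be the event that the sampled pair $(\tau_1,\tau_2)$ satisfies (2.5).

On $A_\Lambda$, take two branches $\tau,\tau'$ as in Definition 2.1. By (2.1),

$$
\frac1{2\Lambda}\le\operatorname{tr}G_\tau\le\frac\Lambda2\,\mu(\tau).
$$

So $\mu(\tau)\ge\Lambda^{-2}$, and the same holds for $\tau'$. If $x_1$ falls in $\tau$ and $x_2$ in $\tau'$, then almost surely $(\tau_1,\tau_2)=(\tau,\tau')$. Consequently,

$$
\mathbb P(A_\Lambda)\le\Lambda^4\,\mathbb P(A'_\Lambda).
$$

The eigenvalues of $G_{\tau_i}$ are those of $G_{\widetilde\tau_i}$ multiplied by $\mu(\tau_i)^{1+\beta}\le1$. On $A'_\Lambda$ there are therefore eigenvalues $\widetilde\kappa_i\ge1/(2\Lambda)$ of $G_{\widetilde\tau_i}$, $i=1,2$, such that

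$$
\big|(1+\beta)\,\xi+\log(\widetilde\kappa_1/\widetilde\kappa_2)\big|\le\Lambda^{-7}.
$$

The operator $G_{\widetilde\tau_i}$ has at most $2\Lambda\operatorname{tr}G_{\widetilde\tau_i}$ eigenvalues of this size. Given $\widetilde\tau_1$ and $\widetilde\tau_2$, the variable $\xi$ must thus belong to a fixed set of Lebesgue measure at most

$$
8\Lambda^{-5}\operatorname{tr}G_{\widetilde\tau_1}\operatorname{tr}G_{\widetilde\tau_2}.
$$

By items 3 and 4 of Proposition 2.3, $\mathbb P(A'_\Lambda)\le C_\alpha\Lambda^{-5}$ for a deterministic constant $C_\alpha$. Hence $\mathbb P(A_\Lambda)\le C_\alpha\Lambda^{-1}$. The height of $\mathcal T$ is finite, and the Borel–Cantelli lemma gives the result. $\square$

*Proof of Theorem 3.1.* Given $\gamma$, choose $\theta<\beta$ with $1/(1+\theta)<\gamma$. By item 1 of Proposition 2.3, we can apply Proposition 3.2. Taking $\Lambda=\max\{2,|z|\}$ gives (3.1).

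By Proposition 3.3, there is $j_0\geq1$ such that $\mathcal T$ is not $2^j$-resonant for $j\ge j_0$. Given $\lambda\ge0$, we apply the lower bound of Proposition 3.2 with the smallest $\Lambda=2^j\ge\lambda$ such that $j\ge j_0$. This gives (3.2). $\square$

## 4. Upper and lower bounds for the control cost: Proof of Theorem 1.2

### 4.1. The upper bound

Since $\mathcal K_\rho$ is nonincreasing, we may assume $T\le1$. As $\gamma$ decreases to $1/(1+\beta)$, the exponent $\gamma/(1-\gamma)$ decreases to $1/\beta$. We fix $\gamma$ with $\gamma/(1-\gamma)\le1/\beta+\varepsilon$.

The solution of (1.2), with $x=\rho$, vanishes at time $T$ if and only if

$$
\phi_k(\rho)\int_0^Tv(T-t)\,e^{-\lambda_kt}\,dt=-e^{-\lambda_kT}\langle y_0,\phi_k\rangle,\qquad\forall k\ge0 .
$$

With the family of Theorem 1.1, we take

$$
v(t):=-\sum_{k\ge0}\frac{e^{-\lambda_kT}\langle y_0,\phi_k\rangle}{\phi_k(\rho)}\,q_k(T-t).
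$$

By (1.4), $\sum_k(1+\lambda_k)^{-1}<\infty$. By Young's inequality,

$$
(1+\lambda)\,e^{C\lambda^\gamma-\lambda T}\le\exp\big(C'\,T^{-\gamma/(1-\gamma)}\big),\qquad\forall\lambda\ge0 .
$$

Together with (1.5) and (1.6), this shows that the series converges absolutely in $L^2(0,T)$ and that

$$
\|v\|_{L^2(0,T)}\le\exp\big(C\,T^{-\gamma/(1-\gamma)}\big)\|y_0\|.
$$

By biorthogonality, $v$ solves the moment problem. This proves null controllability and the second inequality in (1.7).

### 4.2. The lower bound

We use the test functions of Güichal [14] (see also [13]). For $n\ge1$, let

$$
f:=\sum_{j=0}^n\frac{\phi_j}{\phi_j(\rho)\prod_{0\le i\le n,\ i\ne j}(\lambda_i-\lambda_j)} .
$$

This is well defined by Theorem 1.1. Up to sign, $(e^{-tL}f)(\rho)$ is the divided difference of $\lambda\mapsto e^{-\lambda t}$ at the nonnegative points $\lambda_0,\dots,\lambda_n$. Hence

$$
|(e^{-tL}f)(\rho)|\le\frac{t^n}{n!},\qquad\forall t\geq0.
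$$

On the other hand, $\lambda_0=0$ and $\phi_0=1$, so that

$$
\|e^{-TL}f\|\ge|\langle f,\phi_0\rangle|=(\lambda_1\cdots\lambda_n)^{-1}.
$$

By (1.4), there is $C_0$ such that $\lambda_i\le C_0\,i^{1+\beta}$ for all $i\ge1$. For $T\le1$, inequality (1.3) gives

$$
\mathcal K_\rho(T)\ge\frac{n!}{T^n\,\lambda_1\cdots\lambda_n}\ge\frac1{(C_0T)^n\,(n!)^\beta}\ge\big(C_0Tn^\beta\big)^{-n}.
$$

For small $T$ we choose $n=\lfloor(eC_0T)^{-1/\beta}\rfloor$ and obtain $\mathcal K_\rho(T)\ge e^n$. This is the first inequality in (1.7), and the proof of Theorem 1.2 is complete. $\square$

## 5. Application to other control points and to distributed controls

The root plays no special role. Given a Borel set $\omega\subset\mathcal T$, we also consider

$$
\partial_ty+Ly=1_\omega\,v\quad\text{in }(0,T),\qquad y(0)=y_0, \tag{5.1}
$$

with $v\in L^2(0,T;L^2(\mu))$.

**Theorem 5.1.** *Almost surely, the following properties hold.*

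1. *For $\mu$-almost every $x$, the conclusions of Theorems 1.1 and 1.2 are valid with $x$ in place of $\rho$. In particular, the zero set of every eigenfunction has measure zero.*
2. *For every Borel set $\omega$ with $\mu(\omega)>0$, system (5.1) is null controllable at every time $T>0$. For every $\varepsilon>0$ there is $C$, depending also on $\omega$, such that its cost is at most $\exp(CT^{-1/\beta-\varepsilon})$ for $T\in(0,1]$.*

*Proof.* The operator $L$ does not depend on the choice of the root. Item 1 therefore follows from item 2 of Proposition 2.3 and Fubini's theorem.

For fixed $T$, the function $x\mapsto\mathcal K_x(T)$ is lower semicontinuous by (1.3). It is also nonincreasing in $T$. Hence

$$
C(x):=\sup_{j\ge0}\ 2^{-j(1/\beta+\varepsilon)}\log\mathcal K_x(2^{-j})
$$

is a Borel function, and it is finite almost everywhere by item 1. Choose $\omega'\subset\omega$, of positive measure, on which $C(x)$ is bounded. Integrating (1.3) over $x\in\omega'$, we obtain

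$$
\mu(\omega')\,\|e^{-TL}f\|^2\le\exp\big(CT^{-1/\beta-\varepsilon}\big)\int_0^T\!\!\int_\omega|e^{-tL}f|^2\,d\mu\,dt,\qquad\forall T\in(0,1].
$$

By duality, this is item 2. $\square$

**Remark 5.1.** In item 1, "almost every" cannot be replaced by "every". The function $\phi_1$ is continuous and has mean zero, so it vanishes at some point $x$. For this point, $\mathcal K_x(T)=\infty$ for all $T$. $\square$

## Appendix A. Proof of items 3 and 4 of Proposition 2.3

Let $\mathbf n$ be the excursion measure of the Lévy tree with branching mechanism $\psi(u)=u^\alpha$, and let $\sigma$ denote the total mass. We recall two facts from [9, 10].

- Under $\mathbf n$, the mass $\sigma$ has a density proportional to $s^{-1-1/\alpha}$, and $\mathbf n(1-e^{-\sigma})=1$. Given $\sigma=s$, the tree is a copy of $\mathcal T$ with its measure multiplied by $s$ and its distances by $s^\beta$.
- (Spinal decomposition.) Under $\mathbf n(d\tau)\,\mu(dx)$, the height $h=d(\rho,x)$ is distributed according to Lebesgue measure on $(0,\infty)$. Given $h$, let $U$ be a subordinator on $[0,h]$ with Laplace exponent $\psi'$. The branches grafted on $[\rho,x]$, together with the heights at which they are grafted, are distributed as a Poisson measure with random intensity $dU(s)\,\mathbf n(d\tau)$.

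By these facts and (2.1),

$$
\mathbf n\big(e^{-\sigma}\operatorname{tr}G\big)=\int_0^\infty h\,e^{-\psi'(1)h}\,dh<\infty .
$$

By scaling, the left-hand side is a positive multiple of $\mathbb E\operatorname{tr}G$. This proves item 3.

For item 4, let $F\ge0$ be measurable and set

$$
I(F):=\mathbf n\Big(e^{-\sigma}\iint F(\tau_1,\tau_2)\,d\mu(x_1)\,d\mu(x_2)\Big).
$$

We apply the spinal decomposition to $x_1$. Then $\tau_2$ is the branch containing $x_2$, grafted at some height $s$, and $\tau_1$ consists of the spine above $s$ with the branches it carries.

By the Mecke formula, $\tau_2$ contributes the measure $\sigma e^{-\sigma}\,\mathbf n$. The remaining branches at heights at most $s$ contribute the factor $e^{-U(s)}$. By the compensation formula, the random measure $e^{-U(s)}dU(s)$ has mean $\psi''(1)e^{-\psi'(1)s}ds$, and the increments of $U$ after $s$ form an independent copy of $U$. After integrating in $h-s$, the spinal decomposition shows that $\tau_1$ also contributes $\sigma e^{-\sigma}\,\mathbf n$. Hence

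$$
I(F)=\frac{\psi''(1)}{\psi'(1)}\iint F(\tau_1,\tau_2)\,\sigma_1e^{-\sigma_1}\,\sigma_2e^{-\sigma_2}\,\mathbf n(d\tau_1)\,\mathbf n(d\tau_2), \tag{A.1}
$$

where $\sigma_i$ is the mass of $\tau_i$.

Now take $F$ depending only on $(\widetilde\tau_1,\widetilde\tau_2,\sigma_1/\sigma_2)$. These quantities do not change when the whole tree is rescaled. So $I(F)/I(1)$ is the expectation of $F$ for the tree $\mathcal T$ of mass one.

By (A.1), $\widetilde\tau_1$ and $\widetilde\tau_2$ are independent copies of $\mathcal T$. They are independent of $\sigma_1/\sigma_2$, which is distributed as the quotient of two independent $\mathrm{Gamma}(\beta)$ variables. The logarithm of this quotient has a density proportional to $(\cosh(t/2))^{-2\beta}$, which is bounded. This proves item 4. $\square$
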